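# The Green–Griffiths–Lang conjecture for unitary Shimura varieties of large rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Shimura varieties attached to a Hermitian lattice of rank $N$ over a CM field. We prove that if $N$ exceeds an absolute constant, every smooth projective model is Kobayashi hyperbolic modulo a proper algebraic subset, and every subvariety not contained in this subset is of general type. There is no condition on the field, the signature, the lattice or the level. Outside the same subset we obtain an asymptotically sharp Arakelov inequality without boundary terms. The proof combines a Monge–Ampère mass inequality with bounds for orbital integrals that are uniform in the rank.

## 1. Introduction

Let $Y$ be a smooth projective model of an arithmetic quotient $\Gamma\backslash\mathcal D$ of a bounded symmetric domain. Much of the interest in the Kodaira dimension of $Y$ comes from the conjectures of Green–Griffiths and Lang [GG80, Lan86]. If $Y$ is of general type, they predict that one proper algebraic subset contains all entire curves and all subvarieties that are not of general type. A proof of the assertion on subvarieties has recently been announced (see the account in [SF26]). The assertion on entire curves remains open in higher dimensions (see [EC26]).

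The prediction is known when $\Gamma$ is sufficiently small. In that case Nadel [Nad89] proved that entire curves lie in the boundary, and Brunebarbe [Bru20] proved that all other subvarieties are of general type.

For an arbitrary arithmetic group, an entire curve in $Y$ may branch along elliptic fixed loci and pass through the boundary, so it need not lift to $\mathcal D$. Cadorel, Rousseau and Taji [CRT17] gave a criterion in terms of modular forms vanishing to high order along these loci; see also [CDG19, Ma21]. Following Rousseau and Touzet [RT15], they proved the conjecture for all but finitely many Hilbert modular varieties of each dimension.

For unitary groups at full level, the known results concern the Kodaira dimension. Horinaga and Maeda [HM26a] proved general type in signature $(p,q)$ over an imaginary quadratic field $E$ when $w_E\le p\le q$, $p+q\equiv1\pmod{w_E}$ and $p+q$ is large enough, where $w_E=\#\mathcal O_E^\times$. See [HMY25] for ball quotients and [HM26b] for split forms. These proofs use one cusp form of low weight. Hyperbolicity requires much higher vanishing orders, and requires them also along the canonical singularities.

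The aim of this paper is to prove the full conjecture for all unitary Shimura varieties of large rank; see Theorem 2.1. The main step is the construction of modular forms of arbitrarily small slope along all cusps and all elliptic loci; see Theorem 2.3. We use neither Arthur's multiplicity formula nor the announced results mentioned above.

## 2. Main results

### 2.1. Shimura varieties

Let $F$ be a totally real field of degree $d$ and $E/F$ a CM extension. Let $(L,h)$ be a Hermitian $\mathcal O_E$-lattice of rank $N$, of signature $(p_\tau,q_\tau)$ at the real place $\tau$, and indefinite at some $\tau$. Put $V=L\otimes\mathbb Q$, $G=\mathrm U(V)$ and $\mathfrak g=\operatorname{Lie}G$. The symmetric domain is $\mathcal D=\prod_\tau\mathcal D_{p_\tau,q_\tau}$, of rank $\operatorname{rk}\mathcal D=\sum_\tau\min(p_\tau,q_\tau)$.

For a subgroup $\Gamma\subset\mathrm U(L)$ of finite index, put $X=\Gamma\backslash\mathcal D$. Every connected component of a Shimura variety for $G$ has this form. Let $\mathcal L$ be the determinant of the tautological negative subbundle. It is an ample $\mathbb Q$-line bundle on the Baily–Borel compactification $X^*$, and we use the same letter for its pullbacks.

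### 2.2. Hyperbolicity

**Theorem 2.1.** *For every $0<\varepsilon<1$ there is a constant $N_0$, depending only on $\varepsilon$, with the following property. If $N\ge N_0$, every smooth projective variety $Y$ birational to $X$ contains a proper Zariski closed subset $Z$ such that:*

1. *$Y$ is Kobayashi hyperbolic modulo $Z$. In particular, every nonconstant holomorphic map $\mathbb C\to Y$ has image in $Z$.*
2. *Every irreducible subvariety of positive dimension not contained in $Z$ is of general type, and its resolutions have big cotangent bundle.*
3. *If $f$ is a nonconstant map from a smooth projective curve of genus $g$ to $Y$ whose image is not contained in $Z$, then*
$$0<(2-\varepsilon)\deg f^*\mathcal L\le\operatorname{rk}\mathcal D\cdot(2g-2).$$

Thus $Y$ is of general type and satisfies the Green–Griffiths–Lang conjecture. The degree in (3) is computed through the induced map to $X^*$.

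**Remark 2.2.** Let $F=\mathbb Q$ and $p\le q$. The Hodge bundle of the associated abelian varieties is $2\mathcal L$. Hence (3) bounds the stable height of a family not contained in $Z$ by $(1+\varepsilon)p(2g-2)$, whatever its bad reduction.

The coefficient $2$ in (3) is optimal. If $p<q$, then $V$ contains the sum of $p$ copies of a plane of signature $(1,1)$. The rational translates of the diagonal disc give a Zariski dense set of curves with $2\deg\mathcal L\ge p(2g-2)$.

A lower bound on $N$ is necessary, as the unirational ball quotients of [DM86] show. We have not computed $N_0$, and the proof does not identify $Z$.

### 2.3. Modular forms of small slope

Choose a projective resolution $\overline X\to X^*$ with a simple normal crossing divisor $\Delta=\sum\Delta_i$ containing the exceptional locus and the preimages of the boundary and of the branch locus of $\mathcal D\to X$. The local monodromy $\gamma_i\in\Gamma$ around $\Delta_i$ is defined up to conjugation and scalars. For $\gamma\in\Gamma$, choose an eigenvalue $\lambda_0$ of largest multiplicity and put
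$$\rho(\gamma)=\operatorname{rank}(\gamma-\lambda_0),\qquad \rho_i=\rho(\gamma_i).$$

**Theorem 2.3.** *For every $M>0$ there is a constant $N_1$, depending only on $M$, such that $\mathcal L-Md\sum_i\rho_i\Delta_i$ is big whenever $N\ge N_1$.*

We surround each elliptic locus and each cusp by a tube carrying a singular potential. If the tubes have small total volume, the potentials have a common minorant (Section 3). The volumes are estimated in Sections 4–6, and both theorems are proved in Section 7.

Comparing vanishing conditions with volumes goes back to Tai [Tai82]; see [Ma18, HT06, BT18] for later forms of this idea. The envelope argument uses ideas from [RWN12, Dar17]. For a fixed real group, thin parts and orbital integrals are estimated in [FHR26, ST16]. Here we need uniformity in $N$, which comes from Lemma 4.1. The use of iterated Higgs fields in Section 7 follows [VZ02, Bru20], and the dependence on $\rho_i$ is modelled on the refined Arakelov inequality of [JZ02].

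## 3. Local monodromy and a Monge–Ampère criterion

### 3.1. The domain

Fix a CM type, so that $V_{\mathbb R}=\bigoplus_\tau V_\tau$ is a complex Hermitian space. All subspaces and operators below respect this decomposition. A point $x\in\mathcal D$ gives a splitting $V_{\mathbb R}=V_x^+\oplus V_x^-$ and a positive definite norm $\|\cdot\|_x$.

The *chart centered at $x_0$* sends $x$ to the contraction $z(x)\colon V_{x_0}^-\to V_{x_0}^+$ with graph $V_x^-$. Put
$$\delta(x,x_0)=-\log\det(1-z(x)^*z(x)),\qquad\omega=dd^c\delta(\cdot,x_0),\qquad dd^c=\tfrac{i}{2\pi}\partial\bar\partial.$$
The form $\omega$ is the curvature of $\mathcal L$. We use three standard facts.

* **(F1)** Let $g\in G(F_\infty)$. If the nonzero singular values of $z(gx_0)$ are $\tanh a_i$, the singular values of $g$ at $x_0$ are $e^{\pm a_i}$ and $1$.
* **(F2)** The quantity $\Pi(a)=\det(1+\sqrt{a^*a})$ satisfies $\Pi(a+b)\le\Pi(a)\Pi(b)$ [SS75].
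* **(F3)** If $\mathbf e$ is a local generator of $\mathcal L$ on $\overline X$ and $t$ is a local equation of $\Delta$, then $\log\|\mathbf e\|=O(\log\log|t|^{-1})$ [Mum77].

### 3.2. Local monodromy

A *$\gamma$-arc* is a holomorphic map $x$ from the upper half plane to $\mathcal D$ with $x(\zeta+1)=\gamma x(\zeta)$. We write $y=\operatorname{Im}\zeta$ and $t=e^{2\pi i\zeta}$. A coordinate disc transverse to $\Delta_i$ lifts to a $\gamma_i$-arc.

**Lemma 3.1.** *Let $\gamma\in\Gamma$ and let $x$ be a $\gamma$-arc.*

1. *We have $\gamma=\sigma(1+B)$, where $\sigma\in G(F)$ has finite order, $B\in\mathfrak g$ commutes with $\sigma$, and $B^2=0$. At $x(\zeta)$ we have $\|B\|\le1/y$ and $\|\sigma^j\|\le(1+|j|/y)^2$.*
2. *The map $w\mapsto(1-wB)x(\zeta+w)$ sends the strip $|\operatorname{Im}w|<y/4$ into $\mathcal D$ and intertwines $w\mapsto w+1$ with $\sigma$.*
3. *Let $|t|\le1/2$ and let $\theta=dz/dt$ in the chart centered at $x(\zeta)$. Then $\|\theta\|\le1/|t|$, and $\|\theta\|\le2$ on a subspace of codimension at most $\rho(\gamma)d$.*

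*Proof.* (1) The Schwarz lemma gives $\|z(x(\zeta+j))\|\le|j|/|j+2iy|$, so $\|\gamma^j\|\le1+|j|/y$ by (F1). Hence the Jordan blocks of $\gamma$ have size at most two, and its eigenvalues are roots of unity by Kronecker's theorem. Taking for $j$ a large multiple of the order of $\sigma$ gives the bound on $B$. The last bound follows from $\sigma^j=\gamma^j(1-jB)$.

(2) The element $1-\operatorname{Re}(w)B$ is unitary, and $\operatorname{Im}(w)B$ has norm less than $1/3$ at $x(\zeta+w)$. Therefore the image subspace is negative definite. Equivariance is immediate.

(3) The first bound is the Schwarz lemma. Let $\mathbf v\in V^-_{x(\zeta)}$ be a unit vector with $\gamma\mathbf v=\lambda_0\mathbf v$ on each $V_\tau$. The function $\zeta'\mapsto z(x(\zeta'))\mathbf v$ is bounded by $1$ and vanishes on $\zeta+\mathbb Z$. Dividing it by the Blaschke product $(t'-t)/(1-\bar tt')$, where $t'=e^{2\pi i\zeta'}$, gives $\|\theta\mathbf v\|\le(1-|t|^2)^{-1}$. ∎

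Let $N-s$ be the multiplicity of $\lambda_0$, and let $k$ be the rank of $B$ on the $\lambda_0$-eigenspace of $\sigma$. Then $\rho(\gamma)=s+k$. Section 5 treats the case $k\le s$ and Section 6 the case $k>s$.

### 3.3. The criterion

A function $u$ is *$\omega$-psh* if $u+\delta(\cdot,x_0)$ is plurisubharmonic. A *potential for* a closed set $T\subset\mathcal D$ is a function $u\le0$ which vanishes off $T$ and for which $\max(u,-a)$ is continuous and $\omega$-psh for all $a>0$.

**Proposition 3.2.** *Let $(T_\alpha,u_\alpha)$ be a $\Gamma$-equivariant, locally finite family of closed sets with potentials. Suppose that the average of $\#\{\alpha:x\in T_\alpha\}$ over $X$ is less than $1$. Then there is a $\Gamma$-invariant $\omega$-psh function $\phi\not\equiv-\infty$ with $\phi\le0$ and $\phi\le u_\alpha$ for all $\alpha$.*

*Proof.* Put $n=\dim\mathcal D$ and $\omega_u=\omega+dd^cu$. Let $\Gamma'\subset\Gamma$, and let $u$ be a bounded $\Gamma'$-invariant $\omega$-psh function vanishing off a closed invariant set $T$ of finite volume modulo $\Gamma'$. We claim that
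$$\int_{\Gamma'\backslash T}\omega_u^n=\int_{\Gamma'\backslash T}\omega^n.\tag{3.1}$$
Smoothing the distance to an orbit by an invariant kernel gives compactly supported cutoffs $\chi_m\uparrow1$ on $\Gamma'\backslash\mathcal D$ with $\pm dd^c\chi_m\le O(1/m)\,\omega$. The measures $\mu_j=\omega_u^j\wedge\omega^{n-j}$ agree off $T$, and
$$\int\chi_m(\mu_{j+1}-\mu_j)=\int u\,dd^c\chi_m\wedge\omega_u^j\wedge\omega^{n-j-1}=O(1/m)\,\mu_j(\Gamma'\backslash T).$$
Induction on $j$ proves (3.1).

Put $u_{\alpha,a}=\max(u_\alpha,-a)$. Let $\phi_a$ be the largest $\omega$-psh function below the continuous function $\min(0,\min_\alpha u_{\alpha,a})$. It is bounded and invariant. Its Monge–Ampère measure is carried by the contact set [BT82, Corollary 9.2]. Moreover, if $\phi\le u$ are bounded and $\omega$-psh, then $\omega_\phi^n\le\omega_u^n$ on $\{\phi=u\}$ [GZ17, Chapter 3]. Hence
$$\omega_{\phi_a}^n\le\mathbf 1_{\{\phi_a=0\}}\,\omega^n+\sum_\alpha\mathbf 1_{T_\alpha}\,\omega_{u_{\alpha,a}}^n.$$
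Integrate over $X$ and unfold. Applying (3.1) to $\Gamma$ and to the stabilizers $\Gamma_\alpha$, we obtain
$$\operatorname{vol}\{\phi_a=0\}\ge\operatorname{vol}X-\sum_{\alpha\bmod\Gamma}\operatorname{vol}(\Gamma_\alpha\backslash T_\alpha)>0.$$
This bound does not depend on $a$. The decreasing limit $\phi=\lim_a\phi_a$ therefore vanishes on a set of positive volume. ∎

## 4. Estimates for orbital integrals

Fix a parameter $A\ge1$. In Sections 4–6, $C$ denotes constants depending at most on $A$, and $N$ is large in terms of these constants. For a finite place $v$ of $F$ above $\ell$, let $q_v$ be the size of the residue field and put $d_v=[F_v:\mathbb Q_\ell]$. Absolute discriminants are denoted by $D_F$ and $D_E$.

### 4.1. Lattices and measures

Let $\varpi$ generate the radical of $\mathcal O_{E,v}$. After enlarging $\mathrm U(L)$, we may assume that
$$L_v\subset L_v^\vee\subset\varpi^{-1}L_v,\qquad L_v=L_v^\vee\text{ if $v$ splits}.$$
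Indeed, start with an integral multiple of $L$. At a nonsplit place, if the least $a$ with $\varpi^aL_v^\vee\subset L_v$ is at least $2$, pass to $L_v+\varpi^{a-1}L_v^\vee$ and repeat. At a split place, keep one component and replace the other by its dual. **In Sections 4–6 we take $\Gamma=\mathrm U(L)$ for such a lattice.**

We call $v$ *good* if it is odd, unramified in $E$, and $L_v^\vee$ is a multiple of $L_v$. Otherwise it is *bad*.

Let $R\subset\operatorname{End}_EV$ be the order preserving $L$ and $L^\vee$. It is hereditary and stable under the adjoint involution $*$. Put $\mathfrak k=\mathfrak g\cap R$ and $K_v=G(F_v)\cap R_v$.

The form $\operatorname{tr}(\eta\eta')$ on $\mathfrak g$ is integral on $\mathfrak k$. On a nondegenerate subspace of $\mathfrak g_v$, we give the lattice with basis $\eta_i$ the volume $|\det\operatorname{tr}(\eta_i\eta_j)|_v^{1/2}$. We do the same with parallelepipeds at real places. Thus integral lattices have volume at most $1$. Groups and homogeneous spaces carry the corresponding measures.

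A *class* $\mathcal C$ is the variety of all nonscalar semisimple elements of $G$, or of $\mathfrak g$, with a given characteristic polynomial. Let $N_\lambda$ be the multiplicities of the eigenvalues, and put
$$s=N-\max_\lambda N_\lambda,\qquad r=\dim\mathcal C=N^2-\sum_\lambda N_\lambda^2.$$
Then $sN\le r\le2sN$. A subscript $\sigma$ denotes a centralizer. Let $\mu_v$ be the measure $dg/dg_\sigma$ on each orbit in $\mathcal C(F_v)$.

### 4.2. Auxiliary lemmas

In the next two lemmas, either $(G',\mathcal C')=(G,\mathcal C)$, or $\mathcal C'$ is the fibre over some $\sigma'$ of a power map $\sigma\mapsto\sigma^a$ on $\mathcal C$ and $G'=G_{\sigma'}$. Let $\mu'$ be the measure $dg'/dg_\sigma$ on $\mathcal C'(F_v)$. For $\eta\in\mathfrak g_\sigma$ put
$$J(\eta)=\det(\operatorname{ad}\eta\mid\mathfrak g'/\mathfrak g_\sigma).$$

**Lemma 4.1.** *For every place $v$ and every measurable $f\ge0$ on $\mathfrak g'_v$,*
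$$\int_{\mathcal C'(F_v)}\int_{\mathfrak g_{\sigma,v}}f(\eta)\,|J(\eta)|_v\,d\eta\,d\mu'(\sigma)\le N^s\int_{\mathfrak g_v'}f.$$

*Proof.* The map $(\sigma,\eta)\mapsto\eta$ has Jacobian $J(\eta)$. If $\eta$ is regular semisimple, an element commuting with it is diagonal in its eigenbasis. So the fibre over $\eta$ has at most $N!/\prod N_\lambda!\le N^s$ points. ∎

Call $\xi\in\mathfrak g_\sigma$ *adapted* if it is the sum of a central element of $\mathfrak g_\sigma$ and an element of square zero.

**Lemma 4.2.** *Let $v$ be finite and $\Sigma\subset\mathcal C'(F_v)$. Suppose that each $\sigma\in\Sigma$ has an adapted element $\xi\in\mathfrak k_v$ with $|J(\xi)|_v\ge\kappa$. Then $\mu'(\Sigma)\le N^s2^{\deg J}\kappa^{-4}$.*

*Proof.* Apply Lemma 4.1 to the indicator function of $\mathfrak k'=\mathfrak k_v\cap\mathfrak g'_v$. For every $\alpha\in\overline F_v$,
$$\int_{\mathcal O_v}\log|t-\alpha|_v\,dt\ge-\frac{\log q_v}{q_v-1}\ge-\log2.\tag{4.1}$$
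The polynomial $t\mapsto J(\eta+t\xi)$ has leading coefficient $J(\xi)$. By Jensen's inequality, the mean of $|J|_v$ over $\mathfrak k_\sigma=\mathfrak k'\cap\mathfrak g_\sigma$ is at least $2^{-\deg J}\kappa$.

The ratio $\operatorname{vol}\mathfrak k'/\operatorname{vol}\mathfrak k_\sigma$ is the volume of the projection of $\mathfrak k'$ to $\mathfrak g_\sigma^\perp\cap\mathfrak g'$. Since $(\operatorname{ad}\xi)^3$ kills $\mathfrak g_\sigma$, it maps this projection into the integral lattice $\mathfrak k'\cap\mathfrak g_\sigma^\perp$. The ratio is therefore at most $\kappa^{-3}$. ∎

Now let $v$ be odd. The unitary group $\overline K$ of $R_v/\operatorname{rad}R_v$ is
$$\mathrm{GL}_N,\qquad\mathrm U_{n_0}\times\mathrm U_{n_1},\qquad\text{or}\qquad\mathrm O_{n_0}\times\mathrm{Sp}_{n_1}$$
over $\mathbb F_{q_v}$, according as $v$ is split, inert or ramified. Here $n_0+n_1=N$. For a finite classical group $H$, put $\varkappa(H)=\#H/\#\operatorname{Lie}H$.

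**Lemma 4.3.** *Let $v$ be odd. Consider the elements $\sigma\in K_v$ of a given class whose order is finite and prime to $q_v$. Put $\mathfrak k_\sigma^\perp=\mathfrak k_v\cap\mathfrak g_\sigma^\perp$.*

1. *They form at most $C^s$ conjugacy classes of $K_v$, and at most one if $v$ is good.*
2. *The conjugacy class of $\sigma$ has measure $\operatorname{vol}(\mathfrak k_\sigma^\perp)\,\varkappa(\overline K)/\varkappa(\overline K_\sigma)$, and $\varkappa(\overline K)/\varkappa(\overline K_\sigma)\le C^s$.*
3. *We have $\operatorname{vol}(\mathfrak k_\sigma^\perp)\le q_v^{-s/2}$ if $v$ is bad, and $\operatorname{vol}(\mathfrak k_\sigma^\perp)\le q_v^{-r/8}$ if $v$ ramifies in $E$.*

*Proof.* (1) The map $K_v\to\overline K$ is onto with pro-$\ell$ kernel, so it suffices to count classes in $\overline K$. The eigenvalues can be distributed between the two factors in at most $\prod_{\lambda\ne\lambda_0}(N_\lambda+1)\le2^s$ ways. Each distribution gives at most four classes, and at most one in the linear and unitary cases.

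(2) The Cayley transform on the radical gives $\operatorname{vol}K_v=\varkappa(\overline K)\operatorname{vol}\mathfrak k_v$, and likewise for the centralizer. Also $\mathfrak k_v=\mathfrak k_\sigma\oplus\mathfrak k_\sigma^\perp$. The group $\overline K_\sigma$ is a product of at most $2s+2$ classical groups, each with $1/2\le\varkappa\le3$.

(3) The radical of $R_v$ lies in the kernel of the reduced trace form. Hence $\operatorname{vol}(\mathfrak k_\sigma^\perp)\le q_v^{-(r-\bar r)/2}$, where $\bar r=\dim\overline K/\overline K_\sigma$.

Suppose $v$ is inert and bad, so that $n_0n_1\ne0$. Then $r-\bar r$ is twice the number of pairs of unequal eigenvalues taken one from each factor. Let $\lambda$ be most frequent in the first factor. Let $a$ and $b$ count the eigenvalues different from $\lambda$ in the two factors. There are at least $\max(a,b)\ge s/2$ such pairs.

Suppose $v$ is ramified. Counting roots gives $\bar r\le\frac12r+\frac12\#\{i:\lambda_i^2\ne1\}$. The eigenvalues are stable under inversion, so the last cardinality is at most $2s$. Thus $r-\bar r\ge r/2-s\ge r/4$. ∎

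### 4.3. Global factors

We use the following standard results [Wei82, PR94].

* The Tamagawa number of a unitary group is $2$, and that of $\mathrm{GL}_k$ is $1$.
* Hermitian spaces satisfy the Hasse principle, and $\mathrm{SU}(V)$ has strong approximation.
* For a number field of degree $n$ and discriminant $D$, the class number and the residue of the zeta function are at most $C^nD$. If it is a CM field with quadratic character $\chi$, the class number formula gives $L(1,\chi)^{\pm1}\le C^nD$.

The components of $G(F)\backslash G(\mathbb A_F)/\prod K_v$ have equal volume and are indexed by the determinant. The group $\det K_v$ is the maximal compact subgroup of $\mathrm U_1(F_v)$ if $v$ is unramified in $E$. Otherwise it contains all squares, since $L_v$ has an orthogonal summand of rank at most two. By Hilbert's Theorem 90, there are at most $C^dD_E^2$ components. Therefore every function $f\ge0$ on this double quotient satisfies
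$$(\text{average of $f$ over }\Gamma\backslash G(F_\infty))\le C^dD_E^2\int_{G(F)\backslash G(\mathbb A_F)}f\,dg,\tag{4.2}$$
where $dg$ is the Tamagawa measure.

Let $S_1$ be the set of finite places that lie above a prime $\ell\le2N+1$ or are ramified over $\mathbb Q$. Let $S_2$ be the set of bad places outside $S_1$.

**Lemma 4.4.** *Let $s\ge1$ and $r\ge sN$. Let $a_v\ge0$ be numbers such that:*

* *$\prod_{v\in S_1}a_v\le C^{rd}(CN)^{s\#S_1}$;*
* *for $v\in S_2$ we have $a_v\le C^sq_v^{-s/4}$, and $a_v\le C^sq_v^{-r/16}$ if $v$ ramifies in $E$.*

*Then $N^{Csd}D_E^{Cs}D_F^{-r/4}\prod_{v\in S_1\cup S_2}a_v\le C^{rd}$.*

*Proof.* At most $CdN/\log N$ places lie above primes $\ell\le2N+1$, and the product of their norms is at most $C^{Nd}$. The other places of $S_1$ have $q_v>N$, and the product of their norms is at most $D_F$. Hence
$$(CN)^{s\#S_1}\le C^{rd}D_F^{2s},\qquad D_E\le C^{Nd}D_F^3\prod_{v\in S_2\text{ ramified in }E}q_v.$$
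Since $r\ge sN$ and $N$ is large, the total exponent of $D_F$ is negative. Since $q_v>N$ on $S_2$, each place of $S_2$ contributes at most $1$ in total. ∎

## 5. Tubes around elliptic loci

Let $\mathcal S$ be the set of nonscalar finite order elements $\sigma\in G(F)$ such that $\sigma(1+B)\in\Gamma$ for some $B\in\mathfrak g_\sigma$ with $B^2=0$. For $\sigma\in\mathcal S$ put
$$T_\sigma=\{x\in\mathcal D:\delta(\sigma x,x)\le36Asd\}.$$
If $\sigma$ has order $m$, then $m\sigma\in R$, and $m$ is bounded in terms of $N$ and $d$. By (F1), the family $(T_\sigma)$ is locally finite.

### 5.1. Potentials

**Proposition 5.1.** *There are equivariant potentials $u_\sigma$ for $T_\sigma$ and an absolute constant $c>0$ with the following property. If $\gamma\in\Gamma$ has semisimple part $\sigma$, then $u_\sigma(x(\zeta))\le-cAsd\,y+O_\gamma(1)$ for every $\gamma$-arc and $y\ge1$.*

*Proof.* Choose once and for all a sequence $(c_j)\in\ell^1(\mathbb Z)$ at distance at most $1/4$ from $\mathbf 1_{\{1\}}-\mathbf 1_{\{0\}}$ whose Fourier transform $\hat c$ vanishes on an interval $[-\epsilon_0,\epsilon_0]$. For example, subtract from $\mathbf 1_{\{1\}}-\mathbf 1_{\{0\}}$ its convolution with a wide de la Vallée Poussin kernel.

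Let $x_0\notin T_\sigma$ and use the chart centered at $x_0$. Write $\delta_x=\delta(x,x_0)$, $\delta=\delta(\sigma x_0,x_0)$ and
$$\Xi(x,x')=-\log\det(1-z(x')^*z(x)).$$
Each $z(\sigma^jx_0)$ has rank at most $sd$. We have $-\log(1-b)\le b-\log(1-b^2)$ for $0\le b<1$. Weyl's majorant inequality for eigenvalues therefore gives
$$|\Xi(x,\sigma^jx_0)|\le\sqrt{sd\,\delta_x}+\delta_x,\qquad|\Xi(x,\sigma x_0)|\le\sqrt{sd\,\delta}+\delta\le2\delta.\tag{5.1}$$

Put $f=\Xi(\cdot,\sigma x_0)$ and $g=\sum_jc_j\,f\circ\sigma^j$. Since $f(x_0)=0$ and $f(\sigma x_0)=\delta$, we have $|g(x_0)|\ge\delta/2$. The cross-ratio of the Bergman kernel is invariant, so
$$f(\sigma^jx)-f(\sigma^jx_0)=\Xi(x,\sigma^{1-j}x_0)-\Xi(x,\sigma^{-j}x_0).$$
By (5.1), the holomorphic function $\Psi=g/g(x_0)$ satisfies
$$|\Psi|\le9,\qquad|\Psi(x)-1|\le9\big(\sqrt{sd\,\delta_x}+\delta_x\big)/\delta.$$

Define the $\omega$-psh function
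$$u_{\sigma,x_0}=Asd\,(\log|\Psi|-\operatorname{Re}\Psi+1)-\delta_x.$$
The bracket is at most $\frac12|\Psi-1|^2$ and at most $2|\Psi-1|$. Use the first bound when $\delta_x\le sd$ and the second otherwise. As $\delta>36Asd$, we get $u_{\sigma,x_0}\le0$, with equality at $x_0$.

Put $u_\sigma=\sup_{x_0\notin T_\sigma}u_{\sigma,x_0}$. The functions $\Psi$ are uniformly bounded and the functions $\delta(\cdot,x_0)$ are uniformly Lipschitz. Hence the truncations $\max(u_{\sigma,x_0},-a)$ are equicontinuous, and $u_\sigma$ is a potential for $T_\sigma$.

Finally, compose $f$ with the map in Lemma 3.1(2). This gives a function of period $m$, bounded by $2\delta$ on the strip $|\operatorname{Im}w|<y/4$. Its Fourier coefficients satisfy $|f_l|\le2\delta e^{-\pi|l|y/2m}$. In the sum $g(x(\zeta))=\sum_l\hat c(l/m)f_l$, only terms with $|l|>\epsilon_0m$ occur. Thus $|\Psi(x(\zeta))|=O_m(e^{-\pi\epsilon_0y/2})$ uniformly in $x_0$, which proves the assertion. ∎

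### 5.2. Volumes

Fix $x_0\in\mathcal D$ and a class $\mathcal C$ meeting $\mathcal S$, with elements of order $m$. Put
$$\Sigma_\infty=\{\sigma\in\mathcal C(F_\infty):\delta(\sigma x_0,x_0)\le36Asd\}.$$
For finite $v$, let $\Sigma_v$ be the set of $\sigma\in\mathcal C(F_v)$ such that $\gamma=\sigma(1+B)\in K_v$ for some $B\in\mathfrak g_\sigma$ with $B^2=0$. If $v\nmid m$, then $B=(\gamma^m-1)/m$ is integral and $\Sigma_v\subset K_v$.

Let $r_\ell$ be the number of ordered pairs of eigenvalues whose ratio is a nontrivial root of unity of $\ell$-power order. Note that $\sum_\ell r_\ell\le r$.

**Lemma 5.2.** *We have $\mu_v(\Sigma_v)\le N^sC^{rd_v}$ if $\ell=2$, and $\mu_v(\Sigma_v)\le(CN)^s2^{5r_\ell d_v}$ if $\ell$ is odd.*

*Proof.* Let $\ell=2$ and write $\mathcal O_{E,v}=\mathcal O_v[\vartheta]$. For $a=t+\vartheta$ with $t\in\mathcal O_v$, the element $\xi=a\gamma-\bar a\gamma^{-1}$ of $\mathfrak k_v$ is adapted. The differences of its eigenvalues are
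$$(\lambda-\lambda')\big(a+\bar a/(\lambda\lambda')\big).\tag{5.2}$$
The first factor has absolute value at least $2^{-d_v}$. The second is linear in $t$, and one of its coefficients has absolute value at least $|\vartheta-\bar\vartheta|_v\ge4^{-d_v}$. By (4.1), some $t$ gives $|J(\xi)|_v\ge C^{-rd_v}$. Apply Lemma 4.2.

Let $\ell$ be odd and let $\sigma'$ be the prime-to-$\ell$ part of $\sigma$. It is a limit of powers of $\gamma$, so it lies in $K_v$. By Lemma 4.3, the possible $\sigma'$ have measure at most $C^s$. This also holds if $\sigma'$ is scalar.

Fix $\sigma'$ and put $\gamma''=\gamma\sigma'^{-1}$. The element $\xi=(\gamma''-1)(\gamma''+1)^{-1}$ lies in $\mathfrak k_v$ and is adapted. For $G'=G_{\sigma'}$ we have $\deg J=r_\ell$ and
$$|J(\xi)|_v\ge|\ell|_v^{r_\ell/(\ell-1)}\ge2^{-r_\ell d_v}.$$
Apply Lemma 4.2 to each fibre of $\sigma\mapsto\sigma'$. ∎

**Lemma 5.3.** *We have $\mu_\infty(\Sigma_\infty)\le(C/\sqrt N)^{rd}$.*

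*Proof.* We use the Hilbert–Schmidt norm at $x_0$. Its Lebesgue measure is our measure on $\mathfrak g_\infty$.

*Step 1: a central element.* Let $\sigma\in\Sigma_\infty$. At each real place, divide $\sigma$ by $\lambda_0$ and put
$$\xi=a(\sigma-1)-\bar a(\sigma^{-1}-1),\qquad|a|=1.$$
The logarithm of the modulus of the second factor in (5.2) has mean zero in $a$. The product of the first factors over all real places has modulus at least $1$, being the norm of a nonzero algebraic integer up to a root of unity. So we may choose $a$ at each place such that $|J(\xi)|\ge1$.

By (F1) and (F2), $\xi$ belongs to the star-shaped set $\mathcal B\subset\mathfrak g_\infty$ of elements having rank at most $s$ at each place and $\Pi(\xi)\le C^{sd}$.

*Step 2: a net.* The set $\mathcal B$ has a $\sqrt{sd}$-net $\{\xi_j\}$ with at most $C^{sNd}$ points. To see this, write $\xi=\sum b_i\mathbf u_i\mathbf v_i^*$ in its singular value decomposition. Record the integers $n_i=\lceil\log_2(1+b_i)\rceil$. Their sum is at most $Csd$, so there are at most $C^{sd}$ choices. Then record $\mathbf u_i$ up to $2^{-n_i}/10$ and $b_i\mathbf v_i$ up to $1/10$. This gives at most $\prod_i(C2^{n_i})^{4N}$ further choices. Two elements with the same record are within $\sqrt{sd}$, by orthonormality of the singular vectors.

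Put
$$f(\eta)=\sum_j\exp\big(-\pi\|\eta-\sqrt N\xi_j\|^2\big),\qquad\text{so that}\quad\int f\le C^{sNd}.$$

*Step 3: the inner integral.* Let $\eta$ be a random element of $\mathfrak g_\sigma$ with density $e^{-\pi\|\eta\|^2}$, and let $t$ be uniform in $[0,1]$. Write $t\sqrt N\xi=\sqrt N\xi_j+\eta_t$ with $\|\eta_t\|^2\le sNd$. Translation by $t\sqrt N\xi$ shows that the Lebesgue integral of $f|J|$ over $\mathfrak g_\sigma$ is at least
$$\mathbb E\Big[e^{-2\pi\langle\eta,\eta_t\rangle-\pi\|\eta_t\|^2}\,\big|J(\eta+t\sqrt N\xi)\big|\Big].$$
We have $\int_0^1\log|t-\alpha|\,dt\ge-\log2e$ for all $\alpha\in\mathbb C$. By Jensen's inequality, the expectation is at least $e^{-\pi sNd}(\sqrt N/2e)^{rd}$.

*Step 4: comparison of measures.* Our measure on $\mathfrak g_\sigma$ is $\kappa$ times Lebesgue measure for some $\kappa>0$. The matrix of the trace form in an orthonormal basis of $\mathfrak g_\infty$ is orthogonal, so its complementary principal minors have equal modulus. It follows that $\kappa^2$ is the Jacobian of the projection of $\mathfrak g_\sigma^\perp$ onto the Euclidean complement of $\mathfrak g_\sigma$. The map $\operatorname{ad}\xi$ factors through this projection. Hence
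$$1\le|J(\xi)|\le\kappa^2\,\Pi(\operatorname{ad}\xi)\le\kappa^2\,\Pi(\xi)^{2N}\le\kappa^2C^{sNd}.$$
Lemma 4.1, applied at all real places together, now gives the result. ∎

**Proposition 5.4.** *For each $s\ge1$, the average over $X$ of the number of $\sigma\in\mathcal S$ with invariant $s$ and $x\in T_\sigma$ is at most $(C/\sqrt N)^{sNd}$.*

*Proof.* The eigenvalues are roots of unity of degree at most $2Nd$ over $\mathbb Q$. So there are at most $(CNd)^{8s}\le C^{sNd}$ classes, and we may fix one.

Write $E[\sigma]=\prod E_i$. The $E_i$ are CM fields, and their degrees $n_i=[E_i:E]$ have sum at most $s+1$. The centralizer $G_\sigma$ is a product of unitary groups for the fields $E_i$. Let $\chi_i$ and $\chi$ be the quadratic characters attached to $E_i$ and $E$, and put $\Lambda=\prod_iL(\cdot,\chi_i)/L(\cdot,\chi)$.

By the Hasse principle, distinct rational conjugacy classes remain distinct over $\mathbb A_F$. Unfolding therefore bounds the adelic integral of the counting function by
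$$2^{s+1}D_F^{-r/2}\,\Lambda(1)\,\mu_\infty(\Sigma_\infty)\prod_{v<\infty}a_v,\qquad a_v=\Lambda_v(1)^{-1}\mu_v(\Sigma_v).$$
Hadamard's inequality for a Vandermonde determinant gives $D_{E_i}\le D_E^{n_i}n_i^{2dn_i}$. Hence $\Lambda(1)\le N^{Csd}D_E^{Cs}$. Also $\Lambda_v(1)^{-1}\le C^s$.

If $\ell\mid m$, adjoining the $\ell$-th roots of unity to $E$ gives an extension of degree at most $N$. Then either $\ell\le2N+1$, or every place of $F$ above $\ell$ is ramified. So Lemma 4.3 applies to $\Sigma_v$ for all $v\notin S_1$.

For $v\notin S_1\cup S_2$, that lemma and the orders of the finite linear and unitary groups give $a_v\le\exp(Csq_v^{-2})$. The product over these places is at most $C^{sd}$. By Lemmas 4.3 and 5.2, the remaining $a_v$ satisfy the hypotheses of Lemma 4.4. Combining that lemma with (4.2) and Lemma 5.3 bounds the average by $(C/\sqrt N)^{rd}$. ∎

## 6. Tubes at the boundary

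Let $W\subset V$ be totally isotropic of dimension $k\ge1$. Let $P$ be its stabilizer, with Lie algebra $\mathfrak p$ and nilradical $\mathfrak n$. The trace form identifies $\mathfrak n$ with the dual of $\mathfrak g/\mathfrak p$.

We put a norm on the line $\det\mathfrak n$ at every place. At a finite place it is the geometric mean of the norms defined by $\mathfrak k_v\cap\mathfrak n$ and $\mathfrak k_v^\vee\cap\mathfrak n$, where $\mathfrak k^\vee$ is the dual lattice. At the real places it comes from the Hilbert–Schmidt norm at $x$. Let $H_x(W)$ be the product of the norms of a rational generator, and put
$$T_W=\{x\in\mathcal D:H_x(W)\le A^{k(N-k)d}\}.$$
These sets form a locally finite family by Northcott's theorem.

### 6.1. Potentials

**Proposition 6.1.** *There are equivariant potentials $u_W$ for $T_W$ with the following property. Let $\gamma$ be as in Lemma 3.1 with $k>s$. Then there is a subspace $W$ of dimension $k$ such that $u_W(x(\zeta))\le kd-2^{-11}Akd\,y$ for every $\gamma$-arc and all $y\ge y_0(\gamma)$.*

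*Proof.* Let $Q_x$ be the quotient of the form $-h$ under the surjection $V_x^-\to V_{\mathbb R}/W_{\mathbb R}^\perp$. The kernel is a point of the symmetric domain of $W^\perp/W$, whose tautological determinant has nonnegative curvature. Hence $\log\det Q_x$ is $\omega$-psh.

Take a Witt decomposition $V_{\mathbb R}=W_{\mathbb R}\oplus U^+\oplus U^-\oplus W'$. The vector $\mathbf v(x)\in V_x^-$ with prescribed components in $U^-\oplus W'$ is holomorphic in $x$, and $-h(\mathbf v,\mathbf v)$ is plurisuperharmonic. Minimizing over the component in $U^-$ shows that $x\mapsto Q_x(\varphi)$ is plurisuperharmonic for each fixed $\varphi$.

Both $H_x(W)^{-1}$ and $(\det Q_x)^{N-k}$ transform by the modulus character of $P(F_\infty)$, and this group is transitive on $\mathcal D$. We may therefore choose a basis in which
$$b(x):=(\det Q_x)^{1/kd}=A\,H_x(W)^{-1/(k(N-k)d)}.$$
Put
$$u_W=\sup_{\Theta>0,\ \det\Theta\ge1}\big(\log\det(\Theta Q_x)-\operatorname{tr}(\Theta Q_x)+kd\big).$$
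Each function in the supremum is $\omega$-psh. Explicitly, $u_W=0$ for $b\le1$ and $u_W=kd(\log b-b+1)$ for $b\ge1$. So $u_W$ is a potential for $T_W$, and $u_W\le kd(1-b/2)$.

Now let $\gamma$ have $k>s$. Then $s<N/2$, so $\lambda_0\in E$, and we may assume $\lambda_0=1$. Let $e$ be the projector onto the fixed space of $\sigma$. Put $B_1=e(\gamma-1)$ and $W=\operatorname{im}B_1$. Since $e$ is the average of the powers of $\sigma$, Lemma 3.1(1) gives $\|B_1\|\le2/y$ for large $y$.

Let $R'$ be the sum of the intersections of $R$ with the four blocks of $\operatorname{End}V$ defined by $e$ and $1-e$. It is stable under left and right multiplication by $B_1$. The integral element $(\gamma-1)^2$ kills $eV$. On $(1-e)V$, which has dimension $s$, it is invertible with eigenvalues of modulus at most $4$. Using it on the left and then on the right gives $[R:R']\le2^{8sNd}$. So $\mathfrak k$ has an $\operatorname{ad}B_1$-stable sublattice of at most this index.

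The flag $W\subset W^\perp$ filters $\mathfrak g$ with graded pieces $\mathfrak g_{-2},\dots,\mathfrak g_2$. The maps $\operatorname{ad}B_1\colon\mathfrak g_{-1}\to\mathfrak g_1$ and $(\operatorname{ad}B_1)^2\colon\mathfrak g_{-2}\to\mathfrak g_2$ are isomorphisms, between spaces of dimensions $2k(N-2k)$ and $k^2$. Their determinants define a nonzero rational element of
$$\operatorname{Hom}(\det\mathfrak g/\mathfrak p,\det\mathfrak n)=(\det\mathfrak n)^{\otimes2}.$$
The product of its norms at the finite places is at most $2^{8sNd}$. Its norm at each real place is at most $(2\|B_1\|)^{2k(N-k)}$. Therefore
$$H_{x(\zeta)}(W)\le2^{4sNd}(4/y)^{k(N-k)d}\le(2^{10}/y)^{k(N-k)d},$$
that is, $b\ge2^{-10}Ay$. ∎

### 6.2. Volumes

**Proposition 6.2.** *The average over $X$ of the number of $W$ of dimension $k$ with $x\in T_W$ is at most $(C/N^{1/4})^{kNd}$.*

*Proof.* Put $\mathcal F=G/P$. Let $s$ and $r$ be the invariants of a class with multiplicities $(k,N-2k,k)$. Then $k\le s\le2k$ and $r=2\dim\mathcal F$. Our norms on $\det\mathfrak n$ form a metric on the canonical bundle of $\mathcal F$, so they define a measure on each $\mathcal F(F_v)$. Let $m_v$ be its total mass.

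Put $\Lambda=\zeta_E$ if $2k<N$ and $\Lambda=\zeta_F$ if $2k=N$. The modulus character of $P$ is $|\det_W|_E^{N-k}$, and the Tamagawa number of $P$ is at most $2$. Unfolding over $P(F)$ and integrating in the modulus bounds the adelic integral of the counting function by
$$2A^{k(N-k)d}D_F^{-r/4}\,(\operatorname{Res}_1\Lambda)\prod_{\tau}m_\tau\prod_{v<\infty}\Lambda_v(1)^{-1}m_v.\tag{6.1}$$

*Real places.* Let the signature be $(p,q)$ with $q\ge N/2$. Then $\mathcal F(F_\tau)$ is fibred over the Grassmannian of $k$-planes in $\mathbb C^p$, with fibre $\mathrm U(q)/\mathrm U(q-k)$. Its metric is comparable to the standard one with absolute constants. The formula for the volumes of spheres and the inequality $1/j!\le e^NN^{-j}$ give
$$m_\tau\le C^{kN}\prod_{i=1}^k\frac1{(q-i)!}\le(C/N^{1/4})^{kN}.$$

*Splittings.* Let $v$ be finite and $W\in\mathcal F(F_v)$. Since $R_v$ is hereditary, it contains an idempotent $e_0$ with image $W$. Isotropy gives $e_0^*e_0=0$. Then $e=e_0(1-e_0^*/2)$ is an idempotent with image $W$ such that $ee^*=e^*e=0$ and $2e\in R_v$.

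*Places $v\nmid6$.* Choose a root of unity $a\in\mathcal O_v$ of order prime to $q_v$ with $a^2\ne1$. Put
$$\sigma=ae+a^{-1}e^*+(1-e-e^*)\in K_v.$$
This element determines $W$, and $G_\sigma$ is a Levi subgroup of $P$. For the norm defined by $\mathfrak k_v^\vee\cap\mathfrak n$, the orbit $K_vW$ has mass $\varkappa(\overline K)/\varkappa(\overline K_\sigma)$. The lattice $\mathfrak k_\sigma^\perp$ is the sum of its intersections with $\mathfrak n$ and with the opposite nilradical. Hence
$$[\mathfrak k_v^\vee\cap\mathfrak n:\mathfrak k_v\cap\mathfrak n]=\operatorname{vol}(\mathfrak k_\sigma^\perp)^{-1}.$$
For our norm, the orbit thus has mass $\operatorname{vol}(\mathfrak k_\sigma^\perp)^{1/2}\varkappa(\overline K)/\varkappa(\overline K_\sigma)$. Lemma 4.3 now gives:

* $m_v\le C^s$ in all cases;
* $m_v\le C^sq_v^{-s/4}$ if $v$ is bad, and $m_v\le C^sq_v^{-r/16}$ if $v$ ramifies in $E$;
* $m_v\le\Lambda_v(1)\exp(Cq_v^{-2})$ if $v$ is good.

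*Places $v\mid6$.* The element $\xi=2(e-e^*)$ lies in $\mathfrak k_v$ and has eigenvalues in $\{0,\pm2\}$. Its class $\mathcal C$ is fibred over $\mathcal F$ with fibre $\xi+\mathfrak n$, and $\mathcal C\cap\mathfrak k_v$ contains $\xi+(\mathfrak k_v\cap\mathfrak n)$. So $\mu_v(\mathcal C\cap\mathfrak k_v)$ is at least the mass of $\mathcal F(F_v)$ for the norm defined by $\mathfrak k_v\cap\mathfrak n$. Lemma 4.2 with $\kappa=|4|_v^r$ bounds this by $N^sC^{rd_v}$.

The trace dual of $R_v$ lies in $\varpi^{-1}R_v$, and the different of $E_v/F_v$ divides $2\varpi$. Hence $48\,\mathfrak k_v^\vee\subset\mathfrak k_v$. Passing to our norm therefore costs at most $C^{rd_v}$, and $m_v\le N^sC^{rd_v}$.

Insert these bounds in (6.1), and apply Lemma 4.4 and (4.2). ∎

## 7. Hyperbolicity

We return to an arbitrary lattice $L$ and an arbitrary subgroup $\Gamma\subset\mathrm U(L)$ of finite index.

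### 7.1. Existence of modular forms of small slope

*Proof of Theorem 2.3.* Enlarge $\Gamma$ as in Section 4.1. By Propositions 5.4 and 6.2, the average number of tubes containing a point is at most
$$\sum_{s\ge1}(C/\sqrt N)^{sNd}+\sum_{k\ge1}(C/N^{1/4})^{kNd}.$$
This is less than $1$ when $N$ is large in terms of $A$. Proposition 3.2 gives an invariant $\omega$-psh function $\phi\le0$ lying below all $u_\sigma$ and $u_W$. It is in particular invariant under the original group.

Suppose $\rho_i=s+k>0$. Apply Proposition 5.1 if $k\le s$ and Proposition 6.1 if $k>s$. Near a general point of $\Delta_i=\{t=0\}$ we get
$$\phi\le c'A\rho_id\log|t|^2+O(1),$$
where $c'>0$ is absolute.

The local weights $\phi-\log\|\mathbf e\|^2$ are plurisubharmonic off $\Delta$. By (F3) they extend across $\Delta$, with Lelong number at least $c'A\rho_id$ along $\Delta_i$. Hence $\mathcal L-c'Ad\sum\rho_i\Delta_i$ is pseudoeffective. Take $A\ge2M/c'$ and average this class with the big class $\mathcal L$. ∎

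### 7.2. An application to hyperbolicity

*Proof of Theorem 2.1.* Apply Theorem 2.3 with $M=1/\varepsilon$. There is a nonzero section $\Phi$ of some $\mathcal L^w$ on $\overline X$ vanishing to order greater than $w\rho_id/\varepsilon$ along every $\Delta_i$. Put
$$\psi=\frac\varepsilon w\log\|\Phi\|^2,\qquad Z_0=\Delta\cup\{\Phi=0\},$$
and scale $\Phi$ so that $\psi\le0$. Let $Z$ be the complement of a dense open subset of $Y$ isomorphic to an open subset of $\overline X\setminus Z_0$.

For a tangent vector $\mathbf v$, let $\theta_{\mathbf v}\colon V^-\to V_{\mathbb R}/V^-$ be the Higgs field. Its rank is at most $b:=\operatorname{rk}\mathcal D$. Take coordinates in which $\Delta_i=\{t_i=0\}$, and let $\mathbf v$ be bounded. By Lemma 3.1(3), $\theta_{\mathbf v}$ is the sum of a bounded operator and operators of rank at most $\rho_id$ and norm $O(|t_i|^{-1})$. By (F2) and (F3), there is $\epsilon_1>0$ with
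$$e^\psi\det(1+\theta_{\mathbf v}^*\theta_{\mathbf v})=O\Big(\prod_i|t_i|^{\epsilon_1}\Big).\tag{7.1}$$

Let $\theta$ act as a derivation on the exterior power of $V^-\oplus V_{\mathbb R}/V^-$ that contains $\mathcal L$. Then $\|\theta^j\mathbf e\|=j!\,\|\Lambda^j\theta\|\,\|\mathbf e\|$, with Hilbert–Schmidt norms. By the curvature formula for the Hodge metric, a holomorphic section $\mathbf s$ over a disc with coordinate $t$ satisfies
$$\partial_t\partial_{\bar t}\log\|\mathbf s\|^2\ge\frac{\|\theta^*\mathbf s\|^2-\|\theta\mathbf s\|^2}{\|\mathbf s\|^2},\qquad\partial_t\partial_{\bar t}\log\|\mathbf e\|^2=-\|\theta\|^2.\tag{7.2}$$

(1) Let $f$ be a holomorphic map from a neighborhood of the closed unit disc to $\overline X$, with $f(0)\notin Z_0$. Put $\theta=\theta_{f'}$ and
$$U=\psi\circ f+\log\det(1+\theta^*\theta).$$
The section $\mathbf s=\sum_j\theta^j\mathbf e/j!$ satisfies $\|\mathbf s\|^2=\det(1+\theta^*\theta)\|\mathbf e\|^2$ and $\|\theta\mathbf s\|\le b\|\mathbf s\|$. The inequality of arithmetic and geometric means gives $e^{U/b}\le1+\|\theta\|^2/b$. Hence (7.2) gives, off $f^{-1}(Z_0)$,
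$$\partial_t\partial_{\bar t}U\ge(1-\varepsilon)\|\theta\|^2-b^2\ge(1-\varepsilon)b\,e^{U/b}-2b^2.$$
By (7.1), $U$ is bounded above and tends to $-\infty$ on $f^{-1}(Z_0)$. So $U+2b\log(1-|t|^2)$ attains its maximum at an interior point where it is smooth. At that point,
$$(1-\varepsilon)e^{U/b}(1-|t|^2)^2\le2+2b.$$
Thus $U(0)$, and with it $e^{\psi(f(0))}\|\theta_{f'(0)}\|^2$, is bounded independently of $f$.

A disc in $Y$ centered outside $Z$ induces a disc in $\overline X$. The Kobayashi–Royden metric of $Y$ is therefore bounded below on $Y\setminus Z$ by a continuous Hermitian metric. The Kobayashi pseudodistance is the integral of the Kobayashi–Royden metric [Roy71], so it separates each point of $Y\setminus Z$ from every other point of $Y$.

(2) Let $Y'$ be a resolution of the subvariety. Bigness of the cotangent bundle is a birational invariant, so we may assume that $Y'$ maps to $\overline X$. Let $j\ge1$ be the largest rank of $\theta_{\mathbf v}$ for $\mathbf v\in T_{Y'}$.

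The operators $\theta_{\mathbf v}$ commute and $\theta_{\mathbf v}^{j+1}\mathbf e=0$. By polarization, $\theta_{\mathbf v}^j\mathbf e$ is killed by $\theta_{\mathbf v'}$ for every $\mathbf v'\in T_{Y'}$. By (7.2), the function
$$\log\|\Lambda^j\theta_{\mathbf v}\|^2+\psi+(1-\varepsilon)\log\|\mathbf e\|^2\tag{7.3}$$
is plurisubharmonic on the total space of $T_{Y'}$ away from $Z_0$. It is locally bounded above by (7.1) and (F3), so it extends across $Z_0$.

Thus $\mathcal O(j)-(1-\varepsilon)\mathcal L$ is pseudoeffective on the bundle of lines in $T_{Y'}$. Since $\mathcal L$ is big on $Y'$, the class $\mathcal O(1)+a\mathcal L$ is big for large $a$. It follows that $\mathcal O(1)$ is big, that is, $\Omega^1_{Y'}$ is big. By the theorem of Campana and Păun [CP19], a smooth projective variety is of general type if a tensor power of its cotangent bundle contains a big line bundle. Hence $Y'$ is of general type.

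(3) On a curve, let $j\le b$ be the generic rank of $\theta$ and put $\mathbf s=\theta^j\mathbf e$. The singular value decomposition of $\theta$ gives $\theta\mathbf s=0$ and $\|\theta^*\mathbf s\|=\|\theta\|\,\|\mathbf s\|$. By (7.2), the function (7.3) remains subharmonic when $1-\varepsilon$ is replaced by $2-\varepsilon$. It extends as before, so
$$j(2g-2)-(2-\varepsilon)\deg f^*\mathcal L\ge0.$$
Finally, $\deg f^*\mathcal L>0$ because $\mathcal L$ is ample on $X^*$ and the curve is not contracted. This proves (3). ∎
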